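\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\DD{\mathbb{D}}
\def\F{\mathcal{F}}
\def\cO{\mathcal{O}}
\def\cE{\mathcal{E}}
\def\cC{\mathcal{C}}
\def\cR{\mathcal{R}}
\def\cV{\mathcal{V}}
\def\ee{\mathrm{e}}
\def\be{\mathbf{e}}
\def\sD{\mathsf{D}}
\def\sS{\mathsf{S}}
\def\sH{\mathsf{H}}
\def\sT{\mathsf{T}}
\def\sG{\mathsf{G}}
\def\Mbar{\overline{\mathcal{M}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}

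\title[Convergent Floer theory for trivalent graphs and HMS for all curves]
{Convergent Lagrangian Floer theory for trivalent graphs and homological
mirror symmetry for all curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Auroux, Efimov and Katzarkov attached a Fukaya category to a trivalent
configuration of spheres, and identified it with the derived category of a
maximally degenerate curve over the Novikov field. We prove that their disc
counts converge over $\C$ whenever the plumbing discs of the mirror curve are
disjoint, and that the equivalence holds throughout this range. Allowing
general local coordinates in the propagation rule, we deduce homological
mirror symmetry for every smooth projective curve of genus at least two, over
$\C$ or over the Novikov field, with no hypothesis on its reduction. For the
original binomial rule, convergence holds once all spheres have area greater
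than $\log\frac{3+\sqrt5}{2}$, and this constant is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Homological mirror symmetry for elliptic curves, as proved by Polishchuk and
Zaslow \cite{PZ}, has a feature that is rarely available elsewhere. The series
counting holomorphic polygons converge, and so the equivalence holds over $\C$
for every elliptic curve. Most disc counts are only known to make sense over a
Novikov field, and the mirror is then confined to a formal neighborhood of a
large complex structure limit. See \cite[\S 9]{KS} for the convergence problem,
and \cite{ACLL} for a recent global result on abelian varieties.

For a curve of higher genus on the B-side, Abouzaid and Auroux \cite{AA} treat
maximally degenerating curves in $(\C^*)^2$, and Cannizzo \cite{Ca} treats a
family of genus two curves at the level of cohomology. Both use
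Landau--Ginzburg mirrors. The work closest to ours is that of Auroux, Efimov
and Katzarkov \cite{AEK}. Their A-model is a union $M$ of spheres indexed by
the edges of a trivalent graph, and their holomorphic discs propagate from one
sphere to the next through the triple points. They prove that the resulting
category is equivalent to the derived category of a generalized Tate curve over
the Novikov field. They also indicate an extension to graphs of higher
valence. In either case all components of the special fiber are rational, so
only Mumford curves occur, and the disc counts are formal series.

Our aim is to remove both restrictions. The difficulty can be seen in the
simplest propagation rule.

\begin{example}\label{ex:rule}
Give $\PP^1$ the coordinates $t_0=x$, $t_1=1-1/x$, $t_\infty=1/(1-x)$ at the
points $0,1,\infty$. In \cite{AEK}, a disc which enters a triple point along
the branch $a$ with degree $k\ge1$, and leaves along the branch $b\ne a$ with
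degree $l\ge0$, is weighted by the coefficient of $t_b^l$ in $t_a^{-k}$. This
coefficient is
\[
(-1)^l\binom kl\qquad\text{or}\qquad(-1)^k\binom{l-1}{k-1}
\]
according as $b$ follows or precedes $a$ in the cyclic order $(0,1,\infty)$.
The second expression is zero for $l<k$. Both the number of discs and their
multiplicities can thus grow exponentially with the area.
\end{example}

We work with the following enlargement of the data of \cite{AEK}.

\begin{defi}\label{def:data}
{\bf Combinatorial data} consist of a finite connected trivalent graph $G$,
with vertex set $V$ and edge set $E$ (loops are allowed), together with:
\begin{itemize}
\item a number $A_e>0$ for each edge $e$;
\item a copy $Y_v$ of $\PP^1_\C$ for each vertex $v$;
\item for each half-edge $a$, attached to the vertex $v(a)$, a point
$x_a\in Y_{v(a)}$ and a local holomorphic coordinate $t_a$ vanishing at $x_a$.
\end{itemize}
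We write $\bar a$ for the half-edge opposite to $a$, and quantities indexed by
an edge may also be indexed by its half-edges. The data are {\bf separated} if
each $t_a$ identifies a neighborhood of a closed disc in $Y_{v(a)}$ with a
neighborhood of $\{|t|\le\ee^{-A_a/2}\}$, and the three closed discs in each
$Y_v$ are disjoint.
\end{defi}

Let $\DD=\{z\in\C^E:|z_e|\le1\}$, let $\DD^*\subset\DD$ be the locus where no
$z_e$ vanishes, and set $q_e=z_e\ee^{-A_e}$. The B-side is the curve $X_z$
obtained from the $Y_v$ by the plumbing $t_at_{\bar a}=q_a$. The A-side is the
configuration $M$ of spheres $M_e$ of area $A_e$, with bulk parameters $z_e$.
Its Fukaya category $\F(M,z)$ is defined in Section \ref{s:A}. For the
coordinates of Example \ref{ex:rule} and $z=(1,\dots,1)$, its structure
constants are the series of \cite{AEK} evaluated at $T=\ee^{-1}$. We write
$D^\pi$ for the split-closed derived category.

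\begin{theo}\label{thm:main}
Suppose that the combinatorial data are separated.
\begin{enumerate}
\item The series defining the operations of $\F(M,z)$ converge absolutely, and
uniformly for $z\in\DD$.
\item For every $z\in\DD^*$ there is an equivalence
$D^\pi\F(M,z)\simeq D^b\Coh(X_z)$.
\end{enumerate}
\end{theo}

In (1), discs covering the same domain in $M$ are counted together. Floer
complexes are formed for pairs of objects that are \emph{tame}, which is an
explicit inequality on the areas of strips (Definition \ref{def:tame}). Every
pair becomes tame after a Hamiltonian isotopy. There is also a generating
family of nearly straight Lagrangians in which all transversal pairs are tame.

Let $\Lambda=\C((T^\R))$ be the Novikov field and $\Lambda_0$ its valuation
ring. The structure constants are holomorphic in $z$, so we may also substitute
elements of $\Lambda_0$ for the $z_e$ (see \S\ref{ss:novikov}).

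\begin{theo}\label{thm:all}
For each $g\ge2$ there are finitely many separated combinatorial data with the
following property. Every smooth connected projective curve $X$ of genus $g$
over $\C$ or over $\Lambda$ is isomorphic to $X_z$ for one of these data and
some $z$, and $D^\pi\F(M,z)\simeq D^b\Coh(X)$.
\end{theo}

Thus curves with good reduction, and complex curves far from the boundary of
moduli space, are mirror to trivalent configurations of spheres. The
generalized Tate curves of \cite{AEK} arise from the coordinates of that paper
when all the $z_e$ have positive valuation.

For the original propagation rule, our bound on the areas cannot be improved.

\begin{theo}\label{thm:sharp}
Use the coordinates of Example \ref{ex:rule} at every vertex, and let
$A^*=\log\frac{3+\sqrt5}2$. If $A_e>A^*$ for all $e$, then Theorem
\ref{thm:main} applies. On the other hand, there is such a configuration of
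genus two for which, when all areas equal $A<A^*$, some pair of objects has a
divergent Floer differential, and no Hamiltonian perturbation within our class
of objects makes it converge.
\end{theo}

\begin{remark}
Our objects are the Lagrangian graphs on which the action coordinate is
monotone along each edge. These are also the objects used to prove the
equivalence in \cite{AEK}. We do not use closed curves in $M$. When $t_a$ is
not a M\"obius coordinate, a disc may be reflected at a node back into the
sphere it came from. This is the only change in the propagation rule.
\end{remark}

Section \ref{s:motivation} explains the method and its sources. Section
\ref{s:A} constructs the A-model and proves convergence, and Section \ref{s:B}
describes the B-model. The equivalence is established in Section
\ref{s:equiv}. Theorems \ref{thm:all} and \ref{thm:sharp} are proved in
Sections \ref{s:moduli} and \ref{s:sharp}, and Section \ref{s:epilogue} lists
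what is left open.

\section{Motivation and comparison with other approaches}\label{s:motivation}

A sum over propagating strips is a geometric series $\sum_n(\sD\sS)^n$, where
$\sS$ records the passage through a node and $\sD$ the crossing of a sphere.
Over $\Lambda$ it converges because $\sD$ has positive valuation. Over $\C$,
crude bounds on the individual discs only handle large areas. However, $\sS$
sends the polar parts of a rational function to its Taylor parts. It is
therefore a Grunsky operator, and away from constant terms it is a contraction
for the Dirichlet norm, no matter how close together the plumbing discs are.

On the mirror curve, the same series solves a jump problem. Such series are
well known for small plumbing parameters; see Yamada \cite{Ya},
Grushevsky--Krichever--Norton \cite{GKN} and Hu--Norton \cite{HN}. The
inequality of Grunsky \cite{Gr} is also known for several disjoint discs; see
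for instance \cite{RSS}. Our contribution is to bring these tools to bear on
Floer theory.

The comparison of the two sides by homological perturbation follows \cite{KS}
and \cite{AEK}. In place of the infinite Hamiltonian perturbations of
\cite{AEK} we use a dg category of step functions, similar to the one Kajiura
\cite{Ka} used for lines in the plane. The $A_\infty$-relations come out of the
comparison, so our proofs rely on \cite{AEK} only for definitions.

\section{The A-model: convergent counts of propagating discs}\label{s:A}

\subsection{Objects and morphisms}

A half-edge $a$ of $e$ determines action-angle coordinates
$(\tau_a,\psi_a)\in[0,A_e]\times\R/\Z$ on $M_e$, with
$\omega=d\tau_a\wedge d\psi_a$ and
$(\tau_{\bar a},\psi_{\bar a})=(A_e-\tau_a,-\psi_a)$. The circle $\tau_a=0$ is
collapsed to the node $p_{v(a)}$ of $M$. We orient each edge by choosing one of
its half-edges, and write $(\tau,\psi)$ for the corresponding coordinates. Let
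$b_e\in M_e$ be the point $(A_e/2,1/4)$. The \emph{weight} of a 2-chain $u$
whose boundary avoids the $b_e$ is
\[
W(u)=\ee^{-\omega(u)}\prod_e z_e^{\,u\cdot b_e}.
\]
In particular $W(M_e)=q_e$.

\begin{defi}
An {\bf object} is a subset $L\subset M$, homeomorphic to $G$ and carrying a
unitary local system $\cE$, such that $L\cap M_e$ avoids $b_e$ and is the graph
$\psi=\lambda_e(\tau)$ of a smooth function $\lambda_e:[0,A_e]\to\R$ with
\[
\lambda_e(0)=\theta(L),\qquad \lambda_e(A_e)=-\theta(L)-r_e(L).
\]
Here the {\bf phase} $\theta(L)\in(-\frac12,\frac12)$ is independent of $e$,
and the {\bf rotation numbers} $r_e(L)$ are integers.
\end{defi}

The phase is the direction in which $L$ approaches the nodes. The positive
Hamiltonians of \cite{AEK} increase it, and we build these perturbations into
the objects. Two objects are \emph{isotopic} if they have the same rotation
numbers, local systems and integrals $\int\lambda_e$, and the linear
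interpolation between them avoids the $b_e$. This interpolation is a
Hamiltonian isotopy.

A sequence $(L_0,\dots,L_d)$ is \emph{transversal} if:
\begin{itemize}
\item $\theta(L_0)>\dots>\theta(L_d)$;
\item away from the nodes, the $L_i$ meet transversely;
\item in each sphere, these intersection points avoid $\tau=A_e/2$, and those
of different pairs have different $\tau$-coordinates.
\end{itemize}
For a pair $(L_i,L_j)$ with $i<j$, put $\theta=\theta(L_i)-\theta(L_j)\in(0,1)$
and $r_e=r_e(L_j)-r_e(L_i)$. The \emph{width of the mode} $m\in\Z$ on the edge
$e$ is the function $w_m=\lambda_e^i-\lambda_e^j+m$. It satisfies
\begin{equation}\label{eq:width}
w_m(0)=m+\theta,\qquad w_m(A_e)=m+r_e-\theta.
\end{equation}
The intersection points away from the nodes are the zeros of the $w_m$. A zero
with $w_m'>0$ is a \emph{source} and has degree $0$. A zero with $w_m'<0$ is a
\emph{sink} and has degree $1$. Each node has degree $0$. We set
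\[
CF^*(L_i,L_j)=\bigoplus_{p\in L_i\cap L_j}\Hom(\cE_{i,p},\cE_{j,p}).
\]

\subsection{$A_\infty$-operations: propagating discs}

For $k\ge1$, let $F_{a,k}$ be the unique rational function on $Y_{v(a)}$ whose
only pole is at $x_a$ and which equals $t_a^{-k}+O(t_a)$ there. Put
$F_{a,0}=1$. A rational function $f$ on $Y_v$ with poles only at the marked
points is a constant $\kappa(f)$ plus a linear combination of the $F_{a,k}$
with $k\ge1$. For half-edges $a,b$ at $v$, define
\[
F_{a,k}=\delta_{ab}\,t_b^{-k}+\sum_{l\ge0}C^{ab}_{kl}\,t_b^l\quad(k\ge1),
\qquad K^{ab}_{kl}=\kappa(F_{a,k}F_{b,l})\quad(k,l\ge0).
\]
For M\"obius coordinates $F_{a,k}=t_a^{-k}$, and these are the coefficients of
\cite{AEK}.

We recall the discs counted in \cite[\S 3.2]{AEK}. A \emph{rigid propagating
disc} for a transversal sequence is a map $u$ from a tree of discs to $M$. Its
boundary runs along $L_0,\dots,L_d$ in this order, with inputs
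$p_i\in L_{i-1}\cap L_i$ and an output in $L_0\cap L_d$. The nodes of the
domain map to nodes of $M$. Each component is an orientation-preserving
immersed polygon in one sphere. It meets the nodes of $M$ only at corners, and
its other corners are convex.

A corner at a node of $M$, between $L_i$ and $L_j$, covers $k-\theta$ turns
with $k\ge1$ if it is the corner of its component leading towards the output.
Otherwise it covers $l+\theta$ turns with $l\ge0$. We call $k$ the
\emph{incoming degree} and $l$ the \emph{outgoing degree}. An input at a node
must have $l=0$. The one exception to this description is that an output at a
node is carried by a constant component with exactly two inputs.

The \emph{multiplicity} of $u$ is a product of local factors. A node of the
domain between nonconstant components, entered along $a$ with degree $k$ and
left along $b$ with degree $l$, contributes $C^{ab}_{kl}$. A constant component
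entered with degrees $k,l$ along $a,b$ contributes $K^{ab}_{kl}$, where an
input marked point on it counts as degree $0$. The \emph{sign} of $u$ is a
product over its inputs and output of degree $1$. The input $p_i$ contributes
$+1$ or $-1$ according as $\partial u$ runs along $L_i$ near $p_i$ in the
direction of increasing or decreasing $\tau$. For the output one uses $L_d$.

The \emph{domain} $\beta$ of $u$ is the list of multiplicities with which $u$
covers the components $R_1,\dots,R_n$ of $M\setminus\bigcup L_i$. Only finitely
many discs have a given domain. Let $n_\beta$ be the sum, over these discs, of
the sign times the multiplicity times the multilinear map given by parallel
transport along $\partial u$. We define
\begin{equation}\label{eq:mu}
\mu^d=\sum_\beta n_\beta\,W(\beta):\
CF^*(L_{d-1},L_d)\otimes\dots\otimes CF^*(L_0,L_1)\to CF^*(L_0,L_d).
\end{equation}

These discs have a simple shape. A \emph{strip} of type $(i,j)$ and mode $m$ is
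the region between the graphs of $\lambda^j_e$ and $\lambda^i_e+m$, over an
interval in whose interior $w_m$ has constant sign $\varsigma=\pm1$. We direct
it towards increasing $\tau$ if $\varsigma=1$, and towards decreasing $\tau$
otherwise. So strips run away from sources and towards sinks.

A \emph{trajectory} is a succession of strips which begins at an input $p_i$ of
degree $0$, with type $(i-1,i)$. Consecutive strips are joined in one of two
ways:
\begin{itemize}
\item at a node of $M$, with any degrees $k\ge1$ and $l\ge0$, and with no
change of type;
\item along a common vertical side over an input $p_{j+1}$ or $p_i$ of degree
$1$, where the type $(i,j)$ changes to $(i,j+1)$ or $(i-1,j)$ respectively.
\end{itemize}
The type of a trajectory is the type of its last strip.

\begin{lemma}\label{l:shape}
The rigid propagating discs correspond bijectively to:
\begin{enumerate}
\item[(I)] trajectories of type $(0,d)$ ending at a sink;
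\item[(II)] pairs of trajectories of types $(0,j)$ and $(j,d)$, which end
either over a source of $(L_0,L_d)$, in modes whose sum is the mode of that
source, or at the same node. In the latter case a trajectory may consist of an
input at that node alone.
\end{enumerate}
A change of type $(i,j)\to(i,j+1)$ contributes the sign $\varsigma$, a change
$(i,j)\to(i-1,j)$ contributes $-\varsigma$, and an output at a sink contributes
$\varsigma$.
\end{lemma}

\begin{proof}
Lift a nonconstant component to $[0,A_e]\times\R$, so that its corners at nodes
become vertical sides. The tangent to the boundary makes one full turn. It is
never vertical along an $L_i$, and it turns left at every corner. So $\tau$ has
exactly two local extrema on the boundary, and the polygon is the region
between two piecewise smooth graphs. We call the two extrema its \emph{ends}.
Every corner at a node is an end.

Cut the polygon vertically through the remaining corners. Each piece is a strip
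of some type $(i,j)$. The boundary is oriented counterclockwise, so the output
lies on the side of increasing $\tau$ exactly when $L_i$ is on top. Thus every
strip is directed towards the output. Comparing slopes, a corner that is not an
end is convex exactly when it is an input of degree $1$ or an output of degree
$0$. An end away from the nodes is an input of degree $0$ or an output of
degree $1$. Since a polygon has only two ends, two trajectories can merge only
at the output. This gives (I) and (II), and reversing the construction gives
the converse. For the signs, note that $\partial u$ runs in the direction of a
strip of type $(i,j)$ along $L_j$, and in the opposite direction along $L_i$.
\end{proof}

\subsection{The Grunsky inequality}

From now on the data are separated. Fix $\eta>0$ so small that, with
$\rho_a=\ee^{\eta-A_a/2}$, the closed discs $\{|t_a|\le\ee^\eta\rho_a\}$ are
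still embedded and disjoint. For a function $f$ on $Y_v$, we write its Laurent
expansion in $t_a$ as
\[
f=\sum_{k\ge1}c^-_{a,k}\,t_a^{-k}+\sum_{l\ge0}c^+_{a,l}\,t_a^l.
\]

\begin{lemma}\label{l:grunsky}
\begin{enumerate}
\item Suppose the closed discs of radii $s_a$ are embedded and disjoint, and
$f$ is rational with poles only at the marked points. Then
\[
\sum_{a,\,l\ge1}l\,s_a^{2l}|c^+_{a,l}|^2\le
\sum_{a,\,k\ge1}k\,s_a^{-2k}|c^-_{a,k}|^2.
\]
\item There is a constant $C$ such that
$|C^{ab}_{kl}|,\,|K^{ab}_{kl}|\le C\,\ee^{-\eta(k+l)/2}\rho_a^{-k}\rho_b^{-l}$.
\item Let $0<s_a\le\rho_a$. The functions holomorphic near
$Y_v\setminus\bigcup_a\{|t_a|<s_a\}$ are exactly the sums
$\kappa(f)+\sum c^-_{a,k}F_{a,k}$ with $\limsup_k|c^-_{a,k}|^{1/k}<s_a$. They
satisfy $c^+_{b,l}=\delta_{l0}\,\kappa(f)+\sum_{a,k}C^{ab}_{kl}c^-_{a,k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Stokes' theorem, the integral of $\frac i2df\wedge d\bar f$ over the
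complement of the discs is $\pi$ times the right-hand side minus the left-hand
side. This proves (1).

Apply (1) to $F_{a,k}$, with radii slightly larger than $\ee^\eta\rho_a$. It
gives $|F_{a,k}-t_a^{-k}|\le C(\ee^\eta\rho_a)^{-k}$ on
$\{|t_a|\le\ee^\eta\rho_a\}$. By the maximum principle,
\begin{equation}\label{eq:faber}
|F_{a,k}|\le Cs^{-k}\quad\text{outside }\{|t_a|<s\},
\qquad 0<s\le\ee^\eta\rho_a.
\end{equation}
Cauchy's estimates now give
$|C^{ab}_{kl}|\le C(\ee^\eta\rho_a)^{-k}(\ee^\eta\rho_b)^{-l}$. The identity
$\kappa(f)=c^+_{b,0}-\sum C^{ab}_{k0}c^-_{a,k}$ then bounds $|\kappa(f)|$ by a
constant times the maximum of $|f|$ on the circles
$|t_a|=\ee^{\eta/2}\rho_a$. Together with \eqref{eq:faber}, this proves (2).

In (3), the series converges by \eqref{eq:faber}. Its difference with $f$ has
no polar parts, so it extends to $Y_v$ and is constant.
\end{proof}

Let $\sH^-$ and $\sH^+$ be the Hilbert spaces of sequences indexed by all
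half-edges, with norms
\[
\|c^-\|^2=\sum_{a,\,k\ge1}k\,\rho_a^{-2k}|c^-_{a,k}|^2,\qquad
\|c^+\|^2=\sum_{a,\,l\ge0}\max(l,1)\,\rho_a^{2l}|c^+_{a,l}|^2.
\]
By Lemma \ref{l:grunsky}(2), the $C^{ab}_{kl}$ define a bounded operator
$\sS:\sH^-\to\sH^+$, and so do their absolute values. By Lemma
\ref{l:grunsky}(1), the part of $\sS$ with $l\ge1$ has norm at most $1$. Let
$B$ be the norm of the part with $l=0$. For a pair of objects we let the
entries take values in $\Hom(\cE_{i,v},\cE_{j,v})$, with the Hilbert--Schmidt
norm. This does not affect the bounds.

\subsection{Tame pairs}

A \emph{crossing strip} of a transversal pair is a strip $u$ over the whole
interval $[0,A_e]$, with both ends at nodes and with nowhere vanishing width.
It is determined by the half-edge $a$ along which it starts and its outgoing
degree $l$. By \eqref{eq:width}, it arrives along $\bar a$ with degree
$k=l+r_e$. It exists for all large $l$, and its area is $A_el$ plus a constant.

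Define $\sD:\sH^+\to\sH^-$ by letting each crossing strip send the entry
$(a,l)$ to the entry $(\bar a,k)$, using parallel transport and multiplication
by $W(u)$. Put
\[
\nu(u)=\ee^{-\omega(u)}\rho_e^{-k-l}\sqrt{k/\max(l,1)}.
\]
This tends to zero exponentially as $l\to\infty$. Let $\nu_+$ and $\nu_0$ be
the suprema of $\nu(u)$ over crossing strips with $l\ge1$ and with $l=0$. An
empty supremum is $0$. For $z\in\DD$ we have $|W(u)|\le\ee^{-\omega(u)}$, hence
\begin{equation}\label{eq:contraction}
\|\sD\sS\|^2\le\nu_+^2+B^2\nu_0^2.
\end{equation}

\begin{defi}\label{def:tame}
A transversal pair is {\bf tame} if $\nu_+^2+B^2\nu_0^2<1$. A transversal
sequence is tame if all its pairs are.
\end{defi}

Choose $0<\epsilon<1/4$ with $4\epsilon A_e\le\eta$ for all $e$. Choose
$N\ge1$ such that
\[
\sqrt k\,\ee^{-\eta(k-1/2)}\le
\min\Bigl(\ee^{-\eta},\frac{\sqrt{1-\ee^{-2\eta}}}{B+1}\Bigr)
\quad\text{for all }k\ge N.
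\]
An object is \emph{nearly straight} if, for all $e$, we have $r_e(L)\in N\Z$
and $|\lambda_e(\tau)+r_e(L)\tau/A_e|<\epsilon$ for all $\tau$.

\begin{lemma}\label{l:tame}
\begin{enumerate}
\item Every transversal pair of nearly straight objects is tame.
\item Given an object $L$ and finitely many tame sequences $S_i$, there are
objects $L_\pm$ isotopic to $L$ such that $(L_-,L,L_+)$ and all the
$(L_-,S_i,L_+)$ are tame. If $L$ and the $S_i$ are nearly straight, then
$L_\pm$ can be chosen nearly straight.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A crossing strip has area at least $A_e(k+l)/2-\eta/2$, so
\[
\nu(u)\le\sqrt{k/\max(l,1)}\;\ee^{-\eta(k+l-1/2)}.
\]
If $r_e\le0$, then $l\ge k\ge1$ and $\nu(u)\le\ee^{-\eta}$. Otherwise
$k\ge r_e\ge N$, and the choice of $N$ applies. So $\nu_+\le\ee^{-\eta}$ and
$B^2\nu_0^2<1-\ee^{-2\eta}$.

(2) Modify each $\lambda_e$ near its endpoints so that the phase exceeds all
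the given phases, and restore $\int\lambda_e$ by a small bump away from
$A_e/2$. A generic small isotopy then gives transversality. In the nearly
straight case this can be done within the nearly straight objects, and (1)
applies.

In general, before the generic isotopy, add to each $\lambda_e$ a function of
integral zero, supported in $(0,A_e/2)$, with maximum $R$ and minimum $-R$.
Every crossing strip between the result $L_-$ and one of the given objects now
has $l\ge R-C$ and area at least $A_e(k+l)/2-C$, with $C$ independent of $R$.
So these pairs are tame for large $R$. Add $L_-$ to the given objects, and
construct $L_+$ in the same way with a small phase.
\end{proof}

\subsection{Convergence}

The following proposition is part (1) of Theorem \ref{thm:main}.

\begin{prop}\label{p:conv}
For every tame sequence, $\sum_\beta\|n_\beta\|\,\ee^{-\omega(\beta)}<\infty$.
\end{prop}

\begin{proof}
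Choose $\delta>0$ so small that $\ee^{-(1-\delta)A_e}<\rho_e^2$ for all $e$,
and so that all pairs remain tame when $\omega$ is replaced by
$(1-\delta)\omega$ in the definition of $\nu$. This is possible because
$\nu(u)$ decays exponentially in $l$ while $\omega(u)$ grows linearly. Give a
disc of domain $\beta$ the weight $y^\beta$, where $y$ lies in the polydisc
\[
\Delta=\{y\in\C^n:|y_j|<\ee^{-(1-\delta)\omega(R_j)}\}.
\]
By \eqref{eq:contraction}, the operators $\sD_y$ defined with these weights
satisfy $\sup_{y\in\Delta}\|\sD_y\sS\|<1$.

Call a component of a disc \emph{marked} if it carries an input or the output.
There are at most $d+1$ marked components, and the others are crossing strips.
We sort the discs into finitely many patterns, according to the arrangement of
the marked components, the spheres and generators they involve, and the order
of their corners. Within a pattern, the marked components are linked by strings
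of crossing strips for fixed pairs $(L_i,L_j)$. Summing over such a string
gives $\sS\sum_n(\sD_y\sS)^n$, or $\sum_n(\sD_y\sS)^n$ if the string leads to a
constant component. The marked components contribute as follows.
\begin{itemize}
\item A polygon with an input or the output at one of its ends has bounded
width. There are finitely many such polygons.
\item Suppose both ends of a polygon are nodes of the domain. Its degrees at
the two ends differ by a bounded amount, and either degree $l$ determines it
within the pattern. Its weight is $O(\ee^{-(1-\delta)A_el})$. By the choice of
$\delta$, these polygons define a bounded operator $\sH^+\to\sH^-$ or a bounded
bilinear form on $\sH^+$.
\item A constant component defines a bounded form on $\sH^-$, by Lemma
\ref{l:grunsky}(2).
\end{itemize}
These bounds are uniform on $\Delta$, and they remain true if all matrix
entries are replaced by their absolute values. So the sum over discs with a
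fixed number of components converges absolutely to a holomorphic function of
$y$. The geometric series converge uniformly, so the sum over all discs is
holomorphic on $\Delta$ too.

A disc with $m$ components has a weight of degree at least $m-1$ in $y$. Hence
the Taylor series of this holomorphic function is $\sum n_\beta y^\beta$. It
converges absolutely at every point of $\Delta$, and in particular at
$y_j=\ee^{-\omega(R_j)}$.
\end{proof}

We let $\F(M,z)$ consist of the objects above, with the operations
\eqref{eq:mu} on tame sequences. We will see that it is an
$A_\infty$-pre-category in the sense of \cite{KS}. This means that the
$A_\infty$-relations hold, and that the objects $L_\pm$ of Lemma
\ref{l:tame}(2) are quasi-isomorphic to $L$. By a theorem of Efimov \cite{Ef},
an essentially small $A_\infty$-pre-category over a field is quasi-equivalent
to an $A_\infty$-category, which is unique up to quasi-equivalence. This gives
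the meaning of $D^\pi\F(M,z)$.

\section{The B-model: plumbed curves from combinatorial data}\label{s:B}

\subsection{Curves and vector bundles}

For $z\in\DD^*$, let $P_v=Y_v\setminus\bigcup_a\{|t_a|<|q_a|^{1/2}\}$. The
compact Riemann surface $X=X_z$ is obtained by gluing the $P_v$ along their
boundary circles, using $t_at_{\bar a}=q_a$. We write $\gamma_e\subset X$ for
the circle belonging to $e$. Over the interior of $\DD$, these surfaces extend
to the usual plumbing family of stable curves, with a node for each $z_e$ that
vanishes.

To an object $(L,\cE)$ we attach a bundle $\Phi(L)$ as in \cite[\S 5.1]{AEK}.
It is $\cE_v\otimes\cO$ on $P_v$. Let $a$ be the chosen half-edge of $e$, let
$R_e$ be parallel transport along $e$, and let $u_e(L)$ be the signed region
lying above the graph of $\lambda_e$ and below $\psi=0$. A section $s$ on the
side of $a$ is identified along $\gamma_e$ with the section
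\[
W(u_e(L))\;t_{\bar a}^{-r_e(L)}\,R_e\,s
\]
on the side of $\bar a$. Isotopic objects give the same bundle. If $\cE$ has
rank one, the argument principle gives $\deg\Phi(L)=\sum_er_e(L)$.

Now take a transversal pair $(L_i,L_j)$, and trivialize the local systems along
each edge. For $\tau\ne A_e/2$, let $u_m(\tau)$ be the signed region over
$[0,\tau]$ lying above the graph of $\lambda^j_e$ and below that of
$\lambda^i_e+m$. Put
\[
\be_m(\tau)=W(u_m(\tau))^{-1}\,t_a^m.
\]
After tensoring with $\Hom(\cE_i,\cE_j)$, we regard this as a section of
$\mathcal{H}om(\Phi(L_i),\Phi(L_j))$ near $\gamma_e$, written in the
trivialization on the side of $a$. Since $W$ is multiplicative and
$W(M_e)=q_e$, these sections have three properties.
\begin{enumerate}
\item[(a)] We have $\be_m(0)=t_a^m$, and $\be_m(A_e)$ equals
$t_{\bar a}^{-m-r_e}$ in the trivialization on the side of $\bar a$.
\item[(b)] If a strip $u$ of mode $m$ runs from $\tau$ to $\tau'$, then
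$\be_m(\tau)=W(u)\,\be_m(\tau')$.
\item[(c)] The composition of $\be_m(\tau)$ for $(L_i,L_j)$ with
$\be_{m'}(\tau)$ for $(L_j,L_k)$ is $\be_{m+m'}(\tau)$ for $(L_i,L_k)$.
\end{enumerate}
By (a) and \eqref{eq:width}, a strip leaving a node along $b$ with degree $l$
corresponds to the monomial $t_b^l$. A strip arriving along $b$ with degree $k$
corresponds to $t_b^{-k}$.

\subsection{A dg category of step functions}

Let $\cV,\cV'$ be vector bundles on $X$. Let $\mathcal H_e$ be the space of
germs along $\gamma_e$ of holomorphic sections of $\mathcal{H}om(\cV,\cV')$.
An element $f\in\cC^0(\cV,\cV')$ consists of:
\begin{itemize}
\item sections $f_v$ holomorphic near each $P_v$;
\item step functions $f_e:(0,A_e)\to\mathcal H_e$ with finitely many jumps,
such that $f_e(0^+)$ and $f_e(A_e^-)$ are the restrictions of $f_{v(a)}$ and
$f_{v(\bar a)}$.
\end{itemize}
The values of $f_e$ at its jumps are ignored. An element $J\in\cC^1(\cV,\cV')$
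is a collection of finitely supported functions $J_e:(0,A_e)\to\mathcal H_e$.
Elements of degree $0$ are composed pointwise, and we set
\[
(\partial f)(\tau)=f(\tau^-)-f(\tau^+),\quad
(fJ)(\tau)=f(\tau^-)J(\tau),\quad (Jf)(\tau)=J(\tau)f(\tau^+).
\]
Associativity and the Leibniz rule are immediate, so $\cC$ is a dg category.

\begin{lemma}\label{l:enhance}
$\cC$ is quasi-equivalent to the full subcategory of vector bundles in the
standard dg enhancement of $D^b\Coh(X)$.
\end{lemma}

\begin{proof}
The same formulas define a sheaf $\cR$ of dg $\cO_X$-algebras, with
$\cC(\cV,\cV')=\Gamma(X,\mathcal{H}om(\cV,\cV')\otimes\cR)$. At a point $x$ of
$\gamma_e$, its stalk is $\cO_x$ tensored with the direct limit of the cochain
complexes of all subdivisions of an interval. At other points its stalk is
$\cO_x$. So $\cO_X\to\cR$ is a stalkwise homotopy equivalence.

The terms of $\cR$ are filtered colimits of finite sums of sheaves
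$\iota_*\iota^{-1}\cO_X$, where $\iota$ is the map from some $P_v$ or
$\gamma_e$ to $X$. These compact sets have bases of Stein neighborhoods, so the
terms of $\mathcal{H}om(\cV,\cV')\otimes\cR$ have no higher cohomology. Let
$\mathcal A$ be the Dolbeault algebra. The maps
$\cR\to\cR\otimes_{\cO_X}\mathcal A\leftarrow\mathcal A$ then induce
quasi-equivalences with the Dolbeault enhancement, and GAGA completes the
proof.
\end{proof}

\section{Construction of the equivalence}\label{s:equiv}

\subsection{The jump problem}

Fix $z\in\DD^*$ and a tame pair. Write $CF^*$ for its Floer cochains, and
$\cC^*$ for the morphism complex between the corresponding bundles.

Define $\mathsf p:\cC^0\to CF^0$ as follows. The component of $\mathsf pf$ at
the node $p_v$ is $\kappa(f_v)$. Its component at a source of mode $m$ over
$\tau$ is the coefficient of $\be_m(\tau)$ in $f_e(\tau^+)$. Define
$\mathsf i:CF^1\to\cC^1$ by sending a sink of mode $m$ over $\tau$ to
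$\be_m(\tau)$, supported at $\tau$.

\begin{prop}\label{p:jump}
For every $(J,\xi)\in\cC^1\oplus CF^0$ there is a unique
$(f,\zeta)\in\cC^0\oplus CF^1$ such that
\begin{equation}\label{eq:jump}
\partial f=\mathsf i\zeta-J,\qquad \mathsf pf=\xi.
\end{equation}
\end{prop}

\begin{proof}
Expand $f_e(\tau)=\sum_mf_m(\tau)t_a^m$. The zeros of $w_m$ cut $[0,A_e]$ into
intervals. Each of them is directed from a source or a node to a sink or a
node. The equations prescribe the value of $f_m$ at each source, and its jump
at every point other than a sink of mode $m$. At those sinks they merely
determine $\zeta$. So on each interval, $f_m$ is determined by the data and by
its initial value. An initial value at a node is one of the Laurent
coefficients $c^+$ of the functions $f_v$, and a final value at a node is one
of the coefficients $c^-$.

By (a), (b) and Lemma \ref{l:grunsky}(3), the remaining conditions are
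\[
c^-=\sD c^++h^-,\qquad c^+=\sS c^-+h^+.
\]
Here $h^+$ consists of the constants $\kappa(f_v)$ prescribed by $\xi$, and
$h^-$ collects the contributions of $J$ and of the sources. For large $k$, the
entry $h^-_{a,k}$ is, up to sign, the coefficient of $t_a^{-k}$ in
$\sum_\tau J_e(\tau)$. Hence $\limsup_k|h^-_{a,k}|^{1/k}<|q_a|^{1/2}<\rho_a$,
and $h^-\in\sH^-$. For the same reason, every $f\in\cC^0$ has $c^-\in\sH^-$.
By \eqref{eq:contraction} there is exactly one solution in $\sH^-$, namely
\begin{equation}\label{eq:neumann}
c^-=\sum_{n\ge0}(\sD\sS)^n(h^-+\sD h^+).
\end{equation}
This proves uniqueness.

For existence, we check that \eqref{eq:neumann} comes from an element of
$\cC^0$. Since $c^+\in\sH^+$, we have $c^+_{a,l}=O(\rho_a^{-l})$. A crossing
strip has weight $O(|q_a|^l)$, so $(\sD c^+)_{a,k}=O((|q_a|/\rho_a)^k)$. As
$|q_a|/\rho_a<|q_a|^{1/2}$, Lemma \ref{l:grunsky}(3) gives functions $f_v$
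holomorphic near $P_v$. Finally, $\sum_mf_m(\tau)t_a^m$ differs from
$f_{v(a)}+\sum_{\tau'<\tau}J_e(\tau')$ by a Laurent polynomial, so it lies in
$\mathcal H_e$.
\end{proof}

Write the solution of \eqref{eq:jump} as
\[
f=\sT J+\Phi^1\xi,\qquad \zeta=\sG J+\tilde\mu^1\xi.
\]
Extend these maps by $\Phi^1=\mathsf i$ on $CF^1$ and $\sG=\mathsf p$ on
$\cC^0$. We claim that $\Phi^1$ and $\sG$ are chain maps for the differential
$\tilde\mu^1$, and that
\begin{equation}\label{eq:homotopy}
\partial\sT+\sT\partial=\Phi^1\sG-\id,\qquad \sG\Phi^1=\id.
\end{equation}
Indeed, these identities follow from \eqref{eq:jump} and uniqueness, because
$(f,0)$ is the solution for the data $(-\partial f,\mathsf pf)$ and
$(0,\zeta)$ is the solution for the data $(\mathsf i\zeta,0)$.

\subsection{Homological perturbation}

Regard $\cC$ as an $A_\infty$-category, with
$\mu^2_\cC(x_2,x_1)=(-1)^{|x_1|}x_2x_1$. We use the perturbation lemma in the
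form of \cite[Proposition 1.12]{Se}. Given \eqref{eq:homotopy}, it says that
the recursive formulas
\begin{align*}
\Phi^d(p_d,\dots,p_1)&=\sum_{j=1}^{d-1}\sT\,\mu^2_\cC\bigl(
\Phi^{d-j}(p_d,\dots,p_{j+1}),\Phi^j(p_j,\dots,p_1)\bigr),\\
\tilde\mu^d(p_d,\dots,p_1)&=\sum_{j=1}^{d-1}\sG\,\mu^2_\cC\bigl(
\Phi^{d-j}(p_d,\dots,p_{j+1}),\Phi^j(p_j,\dots,p_1)\bigr)
\end{align*}
for $d\ge2$ define $A_\infty$-operations $\tilde\mu^d$ and an
$A_\infty$-functor $\Phi$ to $\cC$. We apply it to each tame sequence, keeping
only the morphisms from $L_i$ to $L_j$ with $i<j$.

\begin{prop}\label{p:match}
We have $\tilde\mu^d=\mu^d$ for every $d\ge1$.
\end{prop}

\begin{proof}
Define the amplitude of a trajectory to be the product of its weight,
multiplicity, holonomy and signs. Suppose that
$f=\Phi^{j-i}(p_j,\dots,p_{i+1})$ has degree $0$. We claim that:
\begin{itemize}
\item the coefficient of $\be_m(\tau)$ in $f_e(\tau)$ is the sum of the
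amplitudes of the trajectories of type $(i,j)$, with these inputs, that stop
over $\tau$ in mode $m$;
\item the coefficient of $F_{a,k}$ in $f_v$ is the corresponding sum over
trajectories arriving at $p_v$ along $a$ with degree $k$. An input at $p_v$ by
itself contributes the constant term.
\end{itemize}

For $j-i=1$ this follows from the proof of Proposition \ref{p:jump}. By (b),
moving along a strip multiplies a coefficient by the weight of the strip. Each
factor $\sS$ in \eqref{eq:neumann} inserts a passage through a node, with its
coefficient $C^{ab}_{kl}$. The same proof describes $\sT J$, when $J$ is not
supported over a generator of the pair. Each term $\be_m(\tau)$ of $J$ starts a
strip of mode $m$ at $\tau$, which then propagates in the same way. Its initial
coefficient is $\varsigma$, because $f(\tau^+)-f(\tau^-)=J(\tau)$.

Now let $j-i\ge2$. The map $\sT$ vanishes in degree $0$, its image lies in
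degree $0$, and $\cC^2=0$. So the only terms in the recursion are
\[
\sT\bigl(\mathsf i(p_j)\,\Phi^{j-i-1}(p_{j-1},\dots,p_{i+1})\bigr)
\quad\text{and}\quad
-\sT\bigl(\Phi^{j-i-1}(p_j,\dots,p_{i+2})\,\mathsf i(p_{i+1})\bigr),
\]
where $p_j$, respectively $p_{i+1}$, has degree $1$. By transversality, the
other factor does not jump over this input. By (c), the product changes the
type of a trajectory passing over the input and preserves its width. Then $\sT$
continues the trajectory, with the sign $\varsigma$ in the first term and
$-\varsigma$ in the second. These are the signs of Lemma \ref{l:shape}, and the
claim follows by induction.

An output of degree $1$ is read off from the jump $f(\tau^-)-f(\tau^+)$ at a
sink. This counts the trajectories ending there, with the sign $\varsigma$.
These are the discs of type (I).

An output of degree $0$ is $\mathsf p(f_2f_1)$, where $f_1$ and $f_2$ have
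degree $0$. At a source, (c) shows that this counts pairs of trajectories whose
modes add up to the mode of the source. At a node, it counts pairs of incoming
trajectories with the coefficient $\kappa(F_{a,k}F_{b,l})=K^{ab}_{kl}$. These
are the discs of type (II).

The only infinite sums in this computation are the operators and bilinear forms
in the proof of Proposition \ref{p:conv}, at the point $y_j=W(R_j)$. That proof
shows that the result equals \eqref{eq:mu}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof}

We prove part (2) for any set of objects which is closed under the construction
of Lemma \ref{l:tame}(2), and which contains rank one objects with
$\sum_er_e$ arbitrarily negative. The set of all objects and the set of nearly
straight objects are two examples.

By Proposition \ref{p:match}, the $\mu^d$ satisfy the $A_\infty$-relations and
$\Phi$ is an $A_\infty$-functor. By \eqref{eq:homotopy}, $\Phi^1$ is a
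quasi-isomorphism for every tame pair. Since $\Phi(L_\pm)=\Phi(L)$, the
cocycles $\sG(\id)$ are quasi-isomorphisms $L_-\to L\to L_+$. So we have an
$A_\infty$-pre-category.

Let $x:L_1\to L_2$ be a quasi-isomorphism. Every bundle $\Phi(L)$ is
represented by an object $L_-$ with $(L_-,L_1,L_2)$ tame. Hence $\Phi^1(x)$
induces isomorphisms on all the functors $\Ext^*(\Phi(L),-)$, and it is an
isomorphism by the Yoneda lemma. Thus $\Phi$ is a quasi-equivalence onto the
full subcategory of $\cC$ formed by the bundles $\Phi(L)$.

By Lemma \ref{l:enhance}, it remains to see that these bundles split-generate.
They include line bundles of arbitrarily negative degree. So every coherent
sheaf $\mathcal S$ fits into an exact sequence
$0\to\mathcal K\to\cV_1\to\cV_0\to\mathcal S\to0$, where $\cV_0$ and $\cV_1$
are sums of such line bundles. As $\Ext^2(\mathcal S,\mathcal K)=0$ on a smooth
curve, $\mathcal S$ is a direct summand of the cone of $\cV_1\to\cV_0$. Such
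sheaves generate $D^b\Coh(X)$. \qed

\section{The entire moduli space}\label{s:moduli}

\subsection{Complex curves}

Plumbing parameters are not always local coordinates on moduli space
\cite{Hi}, so the $t_a$ must be chosen with some care. We refer to
\cite[Chapter XI]{ACG} for the deformation theory used here.

\begin{prop}\label{p:versal}
Let $X_0$ be a complex stable curve of genus $g\ge2$. There are separated data
and an interior point $z^0$ of $\DD$ such that $X_{z^0}\cong X_0$ and the
family $X_z$ is a Kuranishi family at $z^0$.
\end{prop}

\begin{proof}
Cut the smooth part of $X_0$ into pairs of pants along disjoint real-analytic
circles $\gamma_e$. Let $G$ be the dual graph, with one edge for each circle
and one for each node. Near each circle choose a univalent holomorphic function
$s_e$ with $|s_e|=1$ on $\gamma_e$. Capping the two sides with discs, by means
of $s_e$ and $s_e^{-1}$, produces spheres $Y_v$. Put $t_a=\ee^{-1}s_e$ and
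$t_{\bar a}=\ee^{-1}s_e^{-1}$. Take $A_e$ slightly less than $2$, and
$z^0_e=\ee^{A_e-2}$. At a node, take any coordinates on the two branches, a
large $A_e$, and $z_e^0=0$. These data are separated, and $X_{z^0}\cong X_0$.

Let $\widetilde X$ be the normalization of $X_0$, and $D$ the preimage of the
nodes. There is an exact sequence
\[
0\to H^1(\widetilde X,T(-D))\to\Ext^1(\Omega_{X_0},\cO_{X_0})\to
\bigoplus_{\text{nodes}}\C\to0.
\]
The Kodaira--Spencer classes of the parameters of the nodes project to a basis
of the last term. For a circle $\gamma_e$, the class of
$\partial/\partial\log q_e$ lies in the first term, and is represented up to
sign by the vector field $s_e\partial_{s_e}$ near $\gamma_e$. By Serre duality,
we must arrange that the functionals
\[
\phi\mapsto\oint_{\gamma_e}\phi\cdot s_e\partial_{s_e}
\]
form a basis of the dual of $H^0(\widetilde X,\omega^{2}(D))$.

We treat each component of $\widetilde X$ separately. On a component, the
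number of circles equals the dimension of this space of quadratic
differentials. Proceed one circle at a time, and take $\phi\ne0$ in the kernel
of the previous functionals. Near the next circle write
$\phi=\sum_na_ns^n(ds/s)^2$. The next functional takes the value
$2\pi i\,a_0$ on $\phi$. If $a_0=0$, choose $n$ with $a_n\ne0$, and replace $s$
by $s'=s\exp(-\varepsilon s^{-n}/n)$ for a small $\varepsilon\ne0$. This moves
the circle only slightly. Since $ds'/s'=(1+\varepsilon s^{-n})\,ds/s$, the
value becomes $2\pi i(-\varepsilon a_n+O(\varepsilon^2))\ne0$. So the
functionals can be made independent. The Kodaira--Spencer map is then an
isomorphism.
\end{proof}

The Kodaira--Spencer map remains an isomorphism near $z^0$, and $\Mbar_g$ is
compact. So finitely many data suffice for all stable curves of genus $g$. If
$X_0$ is smooth then $z^0\in\DD^*$, and Theorem \ref{thm:main} gives the
complex case of Theorem \ref{thm:all}.

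\subsection{Curves over the Novikov field}\label{ss:novikov}

Let $z\in\Lambda_0^E$ have nonzero entries, and suppose that its reduction
$z^0\in\C^E$ is an interior point of $\DD$. Taylor expansion defines a
homomorphism $\ev_z:\cO_{\C^E,z^0}\to\Lambda_0$.

Over a small polydisc $U$ around $z^0$, the tricanonical embedding of the
plumbing family gives a holomorphic map to an affine open subset of a Hilbert
scheme. So the family is defined by a projective curve $\mathcal X$ over the
ring $\cO(U)$. Let $X_z$ be its base change to $\Lambda$ under $\ev_z$.

On the A-side, fix a countable set of nearly straight objects with trivial rank
one local systems, satisfying the conditions of \S\ref{ss:proof}. Such a set is
obtained by starting with the straight objects and applying Lemma
\ref{l:tame}(2) repeatedly. By Proposition \ref{p:conv}, its structure
constants are holomorphic in the interior of $\DD$. Applying $\ev_z$ to them
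defines $\F(M,z)$ over $\Lambda$.

\begin{prop}\label{p:novikov}
The curve $X_z$ is smooth, and there is a $\Lambda$-linear equivalence
$D^\pi\F(M,z)\simeq D^b\Coh(X_z)$.
\end{prop}

\begin{proof}
Let $R\subset\cO(U)$ be the countable ring generated by the structure
constants, the coordinate functions, and the coefficients of a set of equations
for $\mathcal X$. The kernel of $\ev_z$ is a prime ideal of $\cO_{\C^E,z^0}$,
so it defines an irreducible analytic germ. Represent this germ by an
irreducible analytic subset $Z$ of a neighborhood of $z^0$ in $U$. By the
analytic Nullstellensatz and the identity theorem, an element of $R$ vanishes
on $Z$ exactly when $\ev_z$ kills it. The zero set of any other element is
nowhere dense in $Z$.

By Baire's theorem, there is thus a point $z^*\in Z$ such that
$\ev_{z^*}:R\to\C$ and $\ev_z:R\to\Lambda$ have the same kernel. In particular
$z^*\in\DD^*$. The fields $\C$ and $\Lambda$ are algebraically closed, of
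characteristic zero, and of the cardinality of the continuum. Since $R$ is
countable, there is a field isomorphism $\iota:\C\to\Lambda$ with
$\iota\circ\ev_{z^*}=\ev_z$ on $R$. It carries $\F(M,z^*)$ to $\F(M,z)$, and
$X_{z^*}$ to $X_z$. The result now follows from \S\ref{ss:proof}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all} over $\Lambda$]
Let $X$ be a smooth projective curve of genus $g$ over $\Lambda$. The stack
$\Mbar_g$ is proper \cite{DM} and $\Lambda$ is algebraically closed, so $X$ has
a stable model over $\Lambda_0$. Let $X_0$ be its special fiber. Choose one of
our finitely many data, and a point $z^0$, as in Proposition \ref{p:versal}.

The ring $\Lambda_0$ is henselian with residue field $\C$. So the classifying
map of the model lifts to an \'etale chart $(S,s)$ of $\Mbar_g$ at $X_0$. The
maximal ideal of $\cO_{S,s}$ is finitely generated, so it maps into
$T^c\Lambda_0$ for some $c>0$. Hence the map extends to the completion of
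$\cO_{S,s}$. By Proposition \ref{p:versal}, this completion is
$\C[[z-z^0]]$, and the universal curve over it is the pullback of $\mathcal X$.
Therefore $X\cong X_z$ for some $z\in\Lambda_0^E$ reducing to $z^0$. No $z_e$
vanishes, because $X$ is smooth. Proposition \ref{p:novikov} now applies.
\end{proof}

\section{The radius of convergence}\label{s:sharp}

We now prove Theorem \ref{thm:sharp}. Each coordinate $t$ of Example
\ref{ex:rule} is followed in the cyclic order by $1-1/t$. If $|t|\le s<1$, then
$|1-1/t|\ge1/s-1$. So the three discs of radius $s$ are disjoint when
$s(1+s)<1$. For $s=\ee^{-A/2}$ this inequality says that $A>A^*$, which proves
the first assertion.

For the second, let $G$ have two vertices $v,v'$ joined by edges $e_1,e_2,e_3$.
Choose the cyclic orders so that passing from $e_2$ to $e_1$ at $v$ has
coefficient $(-1)^l\binom kl$, and passing from $e_1$ to $e_2$ at $v'$ has
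coefficient $(-1)^k\binom{l-1}{k-1}$. Let all areas equal $A<A^*$. Put
$z=(1,1,1)$ and $q=\ee^{-A}$.

\begin{prop}
Consider any transversal pair with trivial rank one local systems whose
relative rotation numbers satisfy $r_{e_1}=0$ and $r_{e_2}=r\ge1$. Then the
terms $\|n_\beta\|\,\ee^{-\omega(\beta)}$ of the series for $\mu^1$ are
unbounded.
\end{prop}

\begin{proof}
Since $r_{e_1}=0$, the strip leaving $v$ along $e_1$ with degree $0$ ends at a
sink $p'$. To choose an input $p$, follow backwards the strip which arrives at
$v'$ along $e_1$ with degree $1$. If it begins at a source, let $p$ be that
source. Otherwise it is a crossing strip. In that case let $p$ be the beginning
of the strip which arrives at $v$ along $e_2$ with degree $r$. This is either a
source or the node $p_{v'}$, and we can continue from it into the crossing
strip with coefficient $-r$. In both cases, some trajectory from $p$ with
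nonzero multiplicity arrives at $v'$ along $e_1$ with degree $1$.

Consider the discs from $p$ to $p'$ with nonzero multiplicity whose domain is
nonzero in both $M_{e_1}$ and $M_{e_2}$ and zero in $M_{e_3}$. The other strips
leaving $p$ either lie in $M_{e_3}$ or end at a sink in their own sphere, and
there are no reflections. So all these discs travel around the cycle
$v\xrightarrow{e_1}v'\xrightarrow{e_2}v$. A crossing of $M_{e_1}$ with degree
$j$ picks up the sign $(-1)^j$ at each of its ends, and the last passage
through $v$ has coefficient $1$. Hence all these discs are counted with the
same sign, and nothing cancels in $n_\beta$.

For large $j\le l$, a trajectory can make a loop: it crosses $M_{e_1}$ with
degree $j$, leaves $v'$ along $e_2$ with degree $l$, and returns to $M_{e_1}$
with degree $j$. The loop multiplies its amplitude by at least
\[
c\,q^{j+l}\binom{l-1}{j-1}\binom{l+r}{j}\ \ge\
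\frac cl\,q^l\left(\binom lj q^{j/2}\right)^2,
\]
where $c>0$ depends only on the pair. Let $j$ index the largest term in the
binomial expansion of $(1+\sqrt q)^l$. Then $j\to\infty$ as $l\to\infty$, and
the right-hand side is at least
\[
\frac{c}{l(l+1)^2}\Bigl(\sqrt q\,(1+\sqrt q)\Bigr)^{2l}.
\]
Since $A<A^*$, this exceeds $1$ for large $l$. Our trajectory from $p$ can
enter the loop by passing from degree $1$ to degree $l$ at $v'$. It can leave
for $p'$ by passing from degree $l+r$ to degree $0$ at $v$. Both coefficients
are $\pm1$. Repeating the loop gives arbitrarily large terms.
\end{proof}

Hamiltonian perturbations preserve the rotation numbers, so this completes the
proof of Theorem \ref{thm:sharp}.

\begin{remark}
The data of \cite{AEK} allow any coordinates which take the values $1$ and
$\infty$ at the other two marked points. If $t$ is one of these, then each of
the others is $1-t$, $1/t$, $1-1/t$ or $1/(1-t)$. All four have modulus greater
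than $1/2$ when $|t|<1/2$. So Theorem \ref{thm:main} applies to every such
choice once all $A_e>\log4$.
\end{remark}

\section{Epilogue: remaining questions}\label{s:epilogue}

Theorem \ref{thm:all} uses finitely many propagation rules in each genus, and
they need not come from M\"obius coordinates. Separated data with M\"obius
coordinates only produce curves uniformized by classical Schottky groups, and
we have not shown that such data suffice. We have also not treated the
borderline area $A=A^*$, or the disc counts involving closed curves in $M$.
The higher-dimensional picture proposed in \cite[\S 7]{AEK} is not addressed
here.

\end{document}
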